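\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}{Remark}[section]
\newenvironment{proof}[1]{\begin{trivlist}\item[]{\em Proof of #1:}}{\hfill$\Box$\end{trivlist}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\la}{\lambda}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\pa}{\partial}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title{Sharp localization bounds for all Dirichlet eigenfunctions\\ of a convex domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Omega\subset\R^n$ be a bounded convex domain of inner radius $r$. We show that a Dirichlet eigenfunction with eigenvalue $\la$ cannot have half of its mass on a set of volume less than $c_n(|\Omega|r^2\la^{1-n})^{1/3}$. We also show that at most $C_n\varepsilon^{3/2}\la^{n/2}|\Omega|$ orthonormal eigenfunctions with eigenvalues below $\la$ can have half of their mass on a given set of volume $\varepsilon|\Omega|$. Up to the constants, both bounds are attained at every frequency and for every shape of the John ellipsoid. For the ground state the first bound gives Beck's theorem, which settled a conjecture of van den Berg. The main tool is a Lieb--Thirring inequality of third order, obtained by testing a stress tensor against the solution of a Monge--Amp\`ere equation.
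\end{abstract}

\section{Introduction and statement of results}

Let $\Omega\subset\R^n$, $n\geq2$, be a bounded convex domain with inner radius $r$ and diameter $d$. Let $u_1,u_2,\ldots$ be any real orthonormal basis of $L^2(\Omega)$ with
$$
\begin{cases}
(\Delta+\la_k)u_k=0 &\text{in }\Omega,\\
u_k=0 &\text{on }\pa\Omega,
\end{cases}
$$
and $\la_1<\la_2\leq\cdots$. We extend these functions by zero to $\R^n$. An eigenfunction localizes on a set $E$ if a fixed proportion of the probability measure $u_k^2\ud x$ lies in $E$. This paper determines how small $E$ can be, and how many eigenfunctions can localize on the same $E$.

To describe the shape of $\Omega$ we use John's lemma \cite{Jo}. After a rigid motion, $\Omega$ contains the ellipsoid $\{\sum x_j^2/N_j^2<1\}$ and is contained in its dilate by the factor $n$, where
\[
N_1\geq N_2\geq\cdots\geq N_n.
\]
Thus $d$, $r$, $|\Omega|$ and $\la_1$ are comparable to $N_1$, $N_n$, $\prod N_j$ and $N_n^{-2}$.

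For the ground state the answer is known. Chiti \cite{Ch} proved that $\norm{u_1}_\infty\leq C_nr^{-n/2}$. Guided by the example of a thin sector, van den Berg \cite{vdB} conjectured that for convex domains the right hand side can be multiplied by $(r/d)^{1/6}$. Georgiev, Mukherjee and Steinerberger \cite{GMS} proved this in the plane, building on work of Grieser and Jerison \cite{GJ}. Beck \cite{Be} proved it in all dimensions, in the stronger form
\begin{align}\label{eqn:Beck}
\norm{u_1}_\infty^{-2}\geq c_nN_n^n\prod_{j=1}^{n-1}(N_j/N_n)^{1/3}.
\end{align}
His proof uses the log-concavity of $u_1$ and the closeness of $\la_1$ to the first eigenvalues of cross-sections of $\Omega$. Neither is available for a general eigenfunction.

At high frequency, concentration is usually studied through $L^p$ bounds on a fixed domain or manifold. Such bounds were obtained by Smith and Sogge \cite{SS} for smooth boundaries, by Smith \cite{Sm} and Koch, Smith and Tataru \cite{KST} for Lipschitz metrics, and by Blair, Ford and Marzuola \cite{BFM} for polygons. Frank and Sabin \cite{FS} treated orthonormal families on closed manifolds. The constants in these results depend on the geometry, and they do not show the gain from eccentricity in \eqref{eqn:Beck}.

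Our main theorem is uniform in both the eigenvalue and the domain. It involves the volume
\begin{align*}
V(\la)=\left(|\Omega|\,r^2\la^{1-n}\right)^{1/3},\qquad\text{which is comparable to}\qquad N_n\prod_{j=1}^{n-1}(N_j/\la)^{1/3}.
\end{align*}

\begin{thm}\label{thm:Main}
There are constants $c_n,C_n>0$, depending only on $n$, such that the following holds for every measurable $E\subset\Omega$ and every $0<a\leq1$.
\begin{enumerate}
\item[(i)] If $\int_Eu_k^2\geq a$, then $|E|\geq c_na^{(n+3)/3}\,V(\la_k)$.
\item[(ii)] For every $\la>0$,
\[
\#\Big\{k:\la_k\leq\la,\ \int_Eu_k^2\geq a\Big\}\leq C_na^{-(n+3)/2}\left(\frac{|E|}{|\Omega|}\right)^{3/2}\la^{n/2}|\Omega|.
\]
\end{enumerate}
\end{thm}

The factor $\la^{n/2}|\Omega|$ is the one in Weyl's law. So (ii) says that a set of relative volume $\varepsilon$ can trap only a proportion $O(\varepsilon^{3/2})$ of the spectrum. The standard bound $\sum_{\la_k\leq\la}u_k^2\leq C_n\la^{n/2}$ gives $O(\varepsilon)$.

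For $a=\frac12$ both parts are sharp up to the constants. This holds for all $N_1,\ldots,N_n$, all frequencies, and all sizes of $E$ between $V(\la)$ and $|\Omega|$ (see Proposition \ref{prop:sharp}).

\begin{rem}
By log-concavity, the set $E=\{u_1>\frac12\max u_1\}$ carries a fixed proportion of the mass of $u_1$, \cite[Lemma 3.1]{Be}. Since $|E|\leq4\norm{u_1}_\infty^{-2}$, part (i) with $k=1$ gives \eqref{eqn:Beck}.
\end{rem}

Theorem \ref{thm:Main} follows from two estimates for the density of a family of eigenfunctions.

\begin{thm}\label{thm:Lp}
Let $\mathcal J$ be a set of $J$ indices, and let $\rho=\sum_{k\in\mathcal J}u_k^2$. Then
\begin{align}\label{eqn:all}
\int_\Omega\rho^{1+3/n}\ud x\leq C_n\left(\frac J{|\Omega|}\right)^{1/n}\sum_{k\in\mathcal J}\la_k.
\end{align}
If $\la\geq\la_1$ and $\sqrt\la\leq\sqrt{\la_k}\leq\sqrt\la+1/d$ for all $k\in\mathcal J$, then also
\begin{align}\label{eqn:window}
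\int_\Omega\rho^{1+3/n}\ud x\leq C_nJ^{1+1/n}\,V(\la)^{-3/n}.
\end{align}
In particular, $\norm{u_k}_p\leq C_nV(\la_k)^{1/p-1/2}$ for all $k$ and $2\leq p\leq2+6/n$.
\end{thm}

Behind both estimates is an inequality in which no domain or equation appears. For a finite family of real functions $v_k\in H^1(\R^n)$, define the density, kinetic tensor and stress tensor by
\begin{align}\label{eqn:T}
\rho=\sum_kv_k^2,\qquad\Theta=\sum_k\nabla v_k\otimes\nabla v_k,\qquad T=\Theta-\tfrac14\nabla^2\rho.
\end{align}

\begin{thm}\label{thm:LT}
Let $v_1,\ldots,v_J\in H^1(\R^n)$ be real and orthonormal in $L^2(\R^n)$. Suppose that the components $F_j$ of $F=\dv T$ are finite measures, of total variation $\norm{F_j}$. Then
\[
\int_{\R^n}\rho^{1+3/n}\ud x\leq C_n\Big(J\prod_{j=1}^n\norm{F_j}\Big)^{1/n}.
\]
\end{thm}

We prove this in Section \ref{sec:LT}, by pairing $T$ with the Hessian of a solution to a Monge--Amp\`ere equation. That idea is due to Serre \cite{Se}, who applied it to positive tensors. Our tensor is not positive. However, when the right hand side of the equation is $\rho$ itself, the indefinite part of the pairing has a sign after integration, and it controls the variation of the Hessian. The computation is in the spirit of the estimates for optimal transport maps by Caffarelli \cite{Ca}, Kolesnikov \cite{Ko}, and Klartag and Kolesnikov \cite{KK}. We can then freeze the Hessian and apply the classical inequality of Lieb and Thirring \cite{LT}.

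In Section \ref{sec:count} we bound $\norm{F_j}$ by Rellich's identity and deduce \eqref{eqn:all}. There we also give a short proof of van den Berg's $L^\infty$ inequality for every eigenfunction. In Section \ref{sec:volume} we prove \eqref{eqn:window}, using a bound for the flux through hyperplanes. Section \ref{sec:sharp} contains the extremal examples and an open question.

\begin{rem}
We write $X\lesssim Y$ if $X\leq CY$ with $C$ depending only on $n$, and $X\sim Y$ if also $Y\lesssim X$. For symmetric matrices, $A:B=\tr(AB)$ and $A[\xi]=A\xi\cdot\bar\xi$.
\end{rem}

\section{A Lieb--Thirring inequality for the stress tensor}\label{sec:LT}

In this section we prove Theorem \ref{thm:LT}, and we assume its hypotheses throughout. We regularize with the Poisson kernel
\[
K(x)=cL(L^2+|x|^2)^{-(n+1)/2},\qquad\int K=1,
\]
where $L>0$, and set $\rho_K=K*\rho$ and $\Theta_K=K*\Theta$.

Let $\mathcal P$ be the space of positive definite $n\times n$ matrices, with the Riemannian metric $\tr(P^{-1}\mathrm dP\,P^{-1}\mathrm dP)$. The group $GL_n(\R)$ acts transitively on $\mathcal P$ by isometries. For a smooth map $A:\R^n\to\mathcal P$, define
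\[
\gamma_{ab}=\tr\left(A^{-1}\pa_aA\,A^{-1}\pa_bA\right),\qquad\mathcal D=A:\gamma.
\]
Thus $\gamma\geq0$ is the pull-back of the metric, and $\mathcal D$ measures how fast $A$ varies.

\begin{prop}\label{prop:A}
Let $\ell_1,\ldots,\ell_n>0$. There is a smooth map $A:\R^n\to\mathcal P$, with period $\ell_j$ in $x_j$, such that
\begin{align}
\det A&\geq\ell_1\cdots\ell_n\,\rho_K/J,\label{eqn:A1}\\
\int_{\R^n}\left(\Theta_K:A+\rho_K\mathcal D\right)\ud x&\lesssim B:=\int_{\R^n}\tr\Theta\ud x+\sum_{j=1}^n\ell_j\norm{F_j}.\label{eqn:A2}
\end{align}
\end{prop}

\begin{proof}{Proposition \ref{prop:A}}
Let $\T=\prod_j\R/\ell_j\mathbb Z$. We denote by $\rho^\sharp,\Theta^\sharp,T^\sharp,F^\sharp$ the result of convolving with $K$ and then summing over all periods. These are smooth on $\T$, and
\[
\rho^\sharp>0,\qquad\int_\T\rho^\sharp=J,\qquad\dv T^\sharp=F^\sharp.
\]
For every smooth positive function $f$ on $\T$ of mean one, there is a smooth function $\psi$ on $\T$ with $I+\nabla^2\psi>0$ and $\det(I+\nabla^2\psi)=f$; see \cite{Li}, \cite{CL}. We take $f=|\T|\rho^\sharp/J$ and $A=I+\nabla^2\psi$. As $\rho^\sharp\geq\rho_K$, \eqref{eqn:A1} holds.

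On each circle in the $x_j$-direction, $\pa_j\psi$ has mean zero and derivative greater than $-1$. Hence $|\pa_j\psi|\leq\ell_j$, and
\begin{align}\label{eqn:upper}
\int_\T T^\sharp:A=\int_\T\tr\Theta^\sharp-\int_\T F^\sharp\cdot\nabla\psi\leq B.
\end{align}

To bound this pairing from below, let $y=\log\rho^\sharp$ and write
\begin{align}\label{eqn:split}
4T^\sharp=\left(4\Theta^\sharp-\rho^\sharp\nabla y\otimes\nabla y\right)-\rho^\sharp\nabla^2y.
\end{align}
Since $\nabla\rho=2\sum v_k\nabla v_k$, the Cauchy--Schwarz inequality gives $(\pa_e\rho^\sharp)^2\leq4\rho^\sharp\Theta^\sharp[e]$ for every vector $e$. So the matrix in parentheses is non-negative.

Write $A=\nabla^2\phi$ with $\phi=\frac12|x|^2+\psi$, let $(A^{kl})=A^{-1}$, and sum over repeated indices. The functions $y$ and $\log\det A$ differ by a constant, so
\begin{align}\label{eqn:diff}
y_a=\tr(A^{-1}\pa_aA),\qquad y_{ab}=A^{kl}\phi_{abkl}-\gamma_{ab}.
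\end{align}
The matrix $\rho^\sharp A^{-1}$ is a constant multiple of the cofactor matrix of $\nabla^2\phi$, and is therefore divergence free. Multiplying the second identity by $-\rho^\sharp\phi_{ab}$ and integrating by parts, we get
\begin{align}\label{eqn:sign}
-\int_\T\rho^\sharp A:\nabla^2y=\int_\T\rho^\sharp A^{kl}\phi_{abk}\phi_{abl}+\int_\T\rho^\sharp\mathcal D\geq\int_\T\rho^\sharp\mathcal D.
\end{align}
Combining \eqref{eqn:upper}, \eqref{eqn:split} and \eqref{eqn:sign},
\[
\int_\T\left(4\Theta^\sharp:A-\rho^\sharp A[\nabla y]\right)+\int_\T\rho^\sharp\mathcal D\leq4B,
\]
and both integrands are non-negative. The first identity in \eqref{eqn:diff} gives $(\pa_ey)^2\leq n\gamma[e]$, and so $A[\nabla y]\leq n\mathcal D$. It follows that
\[
\int_\T\rho^\sharp\mathcal D\leq4B,\qquad\int_\T\Theta^\sharp:A\leq nB.
\]
Since $A$ is periodic, unfolding these integrals gives \eqref{eqn:A2}.
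\end{proof}

We use the Lieb--Thirring inequality in the following form, \cite{LT}, \cite{FLW}. Let $m\geq1$, and suppose that finitely many functions $w_k\in H^1(\R^m)$ satisfy
\begin{align}\label{eqn:Bessel}
\Big\|\sum_kc_kw_k\Big\|_{L^2}^2\leq M\sum_k|c_k|^2\qquad\text{for all }c_k\in\mathbb C.
\end{align}
Then for every constant positive definite $m\times m$ matrix $P$,
\begin{align}\label{eqn:classical}
\sum_k\int P[\nabla w_k]\geq c_m\left(M^{-2}\det P\right)^{1/m}\int\Big(\sum_k|w_k|^2\Big)^{1+2/m}.
\end{align}
The usual statement has $M=1$ and $P=I$, and the general one follows by a linear change of variables.

The next lemma allows $P$ to vary. Its second part will be needed in Section \ref{sec:volume}.

\begin{lem}\label{lem:freeze}
Let $A:\R^n\to\mathcal P$ be smooth and periodic. For finitely many complex-valued $w_k\in H^1(\R^n)$, set
\[
\rho_w=\sum_k|w_k|^2,\qquad Q=\int\Big(\sum_kA[\nabla w_k]+\rho_w\mathcal D\Big)\ud x.
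\]
\begin{enumerate}
\item[(i)] If the $w_k$ are orthonormal, then $\int(\det A)^{1/n}\rho_w^{1+2/n}\lesssim Q$.
\item[(ii)] Let $\mathcal E$ be a non-empty set of unit vectors, and put $S(P)=\sup_{e\in\mathcal E}\det P/P[e]$. Suppose that the $w_k$ are Schwartz functions whose restrictions to every hyperplane with normal in $\mathcal E$ satisfy \eqref{eqn:Bessel}. Then
\[
\int\left(M^{-2}S(A)\right)^{1/(n-1)}\rho_w^{1+2/(n-1)}\lesssim Q.
\]
\end{enumerate}
\end{lem}

\begin{proof}{Lemma \ref{lem:freeze}}
We localize according to the value of $A$. Fix a non-zero smooth function $\chi\geq0$ on $[0,\infty)$, constant near $0$ and supported in $[0,1]$. For $P\in\mathcal P$ let
\[
\chi_P(x)=\chi\big(\dist(P,A(x))\big).
\]
Let $\mathrm dP$ be the Riemannian volume. By homogeneity, for each $s>0$ the integral $\int\chi_P(x)^s\ud P$ is a positive constant independent of $x$ and $A$. Likewise, all unit balls in $\mathcal P$ have the same volume.

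Where $\dist(P,A(x))\leq1$ we have $\frac13A(x)\leq P\leq3A(x)$. We also have $(\pa_e\chi_P)^2\lesssim\gamma[e]$, and summing over an eigenbasis of $A(x)$ gives $A[\nabla\chi_P]\lesssim\mathcal D$. Therefore
\begin{align}\label{eqn:IMS}
\int_{\mathcal P}\sum_k\int_{\R^n}P[\nabla(\chi_Pw_k)]\ud x\ud P\lesssim Q.
\end{align}
Multiplication by the bounded function $\chi_P$ preserves \eqref{eqn:Bessel} up to a constant. For (i), apply \eqref{eqn:classical} with $m=n$ to the functions $\chi_Pw_k$, replace $\det P$ by $\det A(x)$, and integrate in $P$.

For (ii), fix $P$ and $e\in\mathcal E$. The Schur complement $P_e[\xi']=\min_tP[\xi'+te]$ is a quadratic form on $e^\perp$ with determinant $\det P/P[e]$. Apply \eqref{eqn:classical} with $m=n-1$ and the form $P_e$ on each hyperplane normal to $e$. Integrating over these hyperplanes and taking the supremum over $e$, we obtain
\[
\sum_k\int P[\nabla(\chi_Pw_k)]\gtrsim\left(M^{-2}S(P)\right)^{1/(n-1)}\int(\chi_P^2\rho_w)^{1+2/(n-1)}.
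\]
Since $S(P)\sim S(A(x))$ on the support of $\chi_P$, the claim follows from \eqref{eqn:IMS}.
\end{proof}

\begin{proof}{Theorem \ref{thm:LT}}
Let $A$ be given by Proposition \ref{prop:A}. Apply Lemma \ref{lem:freeze}(i) to the translates $v_k(\cdot-z)$, and integrate against $K(z)\ud z$. By Jensen's inequality and \eqref{eqn:A2},
\[
\int(\det A)^{1/n}\rho_K^{1+2/n}\lesssim B.
\]
With \eqref{eqn:A1}, this gives
\[
\int\rho_K^{1+3/n}\lesssim\left(\frac J{\ell_1\cdots\ell_n}\right)^{1/n}\Big(\int\tr\Theta+\sum_j\ell_j\norm{F_j}\Big).
\]
Letting $L\to0$, we may replace $\rho_K$ by $\rho$, by Fatou's lemma. Finally take $\ell_j=t/(\norm{F_j}+\epsilon)$, let $t\to\infty$, and then let $\epsilon\to0$.
\end{proof}

\section{An upper bound on the number of localized eigenfunctions}\label{sec:count}

For an eigenfunction, the divergence of the stress tensor is carried by $\pa\Omega$. We recall this classical computation, allowing an error term for later use. Let $\nu$ be the outward unit normal and $\mathrm dS$ the surface measure on $\pa\Omega$. Since $\Omega$ is convex, its eigenfunctions lie in $H^2(\Omega)$, \cite[Theorem 3.2.1.2]{Gr}.

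\begin{lem}\label{lem:Rellich}
Let $v\in H^2(\Omega)\cap H^1_0(\Omega)$ be real. Set $b=\pa_\nu v$ on $\pa\Omega$ and $f=(\Delta+\la)v$ in $\Omega$, and extend $v$ and $f$ by zero. Then, as distributions on $\R^n$,
\begin{align}
|\nabla v|^2&=\la v^2+\tfrac12\Delta(v^2)-vf,\label{eqn:trace}\\
\dv\left(\nabla v\otimes\nabla v-\tfrac14\nabla^2(v^2)\right)&=f\nabla v-\tfrac12\nabla(vf)-\tfrac12b^2\nu\ud S.\label{eqn:force}
\end{align}
For every $x_0\in\R^n$ we have Rellich's identity
\begin{align}\label{eqn:Rellich}
\frac12\int_{\pa\Omega}b^2\,(x-x_0)\cdot\nu\ud S=\int_\Omega\left(|\nabla v|^2+\tfrac n2vf+f\,(x-x_0)\cdot\nabla v\right)\ud x.
\end{align}
\end{lem}

\begin{proof}{Lemma \ref{lem:Rellich}}
The field $v\nabla v$ lies in $W^{1,1}(\Omega)$ and has zero trace, which gives \eqref{eqn:trace}. The tensor $\nabla v\otimes\nabla v-\frac12|\nabla v|^2I$ also lies in $W^{1,1}(\Omega)$, and $\nabla v=b\nu$ on $\pa\Omega$. So its extension by zero has divergence
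\[
(f-\la v)\nabla v-\tfrac12b^2\nu\ud S.
\]
Substituting \eqref{eqn:trace} gives \eqref{eqn:force}. Pairing \eqref{eqn:force} with $x-x_0$ gives \eqref{eqn:Rellich}.
\end{proof}

Let $b_k=\pa_\nu u_k$. Suppose that $\overline\Omega$ contains the points $x_0\pm\ell e$, where $|e|=1$. By convexity $(x-x_0)\cdot\nu\geq\ell|e\cdot\nu|$ on $\pa\Omega$, and so \eqref{eqn:Rellich} gives
\begin{align}\label{eqn:direction}
\frac12\int_{\pa\Omega}b_k^2\,|e\cdot\nu|\ud S\leq\frac{\la_k}\ell.
\end{align}
This is where the eccentricity of $\Omega$ enters.

\begin{proof}{\eqref{eqn:all} and Theorem \ref{thm:Main}(ii)}
For the family $(u_k)_{k\in\mathcal J}$, \eqref{eqn:force} gives $F=-\frac12\sum b_k^2\,\nu\ud S$. By \eqref{eqn:direction},
\begin{align}\label{eqn:Fj}
\norm{F_j}\leq N_j^{-1}\sum_{k\in\mathcal J}\la_k.
\end{align}
Since $\prod N_j\sim|\Omega|$, Theorem \ref{thm:LT} gives \eqref{eqn:all}.

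Now let $\mathcal J$ be the set of indices counted in Theorem \ref{thm:Main}(ii). By H\"older's inequality,
\begin{align}\label{eqn:Holder}
(aJ)^{n+3}\leq\Big(\int_E\rho\Big)^{n+3}\leq|E|^3\Big(\int\rho^{1+3/n}\Big)^n.
\end{align}
By \eqref{eqn:all} the right hand side is $\lesssim|E|^3J^{n+1}\la^n/|\Omega|$. Solving for $J$ gives the result.
\end{proof}

\begin{rem}
Convexity was used here only for the $H^2$ regularity and for \eqref{eqn:direction}. Hence \eqref{eqn:all} also holds on any bounded $C^2$ domain that is star-shaped with respect to each point of an ellipsoid, with the volume of that ellipsoid in place of $|\Omega|$.
\end{rem}

Using \eqref{eqn:direction} in one direction is enough for van den Berg's inequality. The proof uses a differential inequality for the mass on parallel slices, a device also found in Hassell and Tao \cite{HT}. We need the bound
\begin{align}\label{eqn:heat}
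u_k^2\leq e^{2t\la_k}\,e^{t\Delta}(u_k^2),\qquad t>0,
\end{align}
where $e^{t\Delta}$ is the heat semigroup of $\R^n$. It follows from the domination of the Dirichlet heat kernel by the free one, and the Cauchy--Schwarz inequality.

\begin{prop}\label{prop:sup}
For every $k$ we have $\norm{u_k}_\infty\lesssim\la_k^{n/4}\big(d\sqrt{\la_k}\big)^{-1/6}$.
\end{prop}

\begin{proof}{Proposition \ref{prop:sup}}
Let $e$ be the direction of a diameter, and let $\mu(t)$ be the integral of $u_k^2$ over $\{x\cdot e=t\}$. Integrate the $e$-component of \eqref{eqn:force} over these hyperplanes, and use \eqref{eqn:direction} with $\ell=d/2$. This shows that the compactly supported distribution
\[
\int_{x\cdot e=t}(\pa_eu_k)^2-\tfrac14\mu''(t)
\]
has total variation at most $2\la_k/d$. It is therefore bounded by $\la_k/d$, and so $\mu''\geq-4\la_k/d$. If $\mu$ attains its maximum at $t_0$, it follows that
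\[
\mu(t)\geq\mu(t_0)-2\la_k(t-t_0)^2/d.
\]
As $\mu\geq0$ and $\int\mu=1$, we get $\mu(t_0)^3\leq9\la_k/(8d)$. Finally, \eqref{eqn:heat} with $t=1/\la_k$ gives $u_k^2\lesssim\la_k^{(n-1)/2}\mu(t_0)$.
\end{proof}

\section{A lower bound on the volume occupied by an eigenfunction}\label{sec:volume}

In this section we prove \eqref{eqn:window}. Theorem \ref{thm:Main}(i) then follows from \eqref{eqn:Holder} with $J=1$, and the $L^p$ bounds in Theorem \ref{thm:Lp} follow by interpolation with $p=2$.

After a dilation we may assume that $\la=1$. Then $d\geq r\gtrsim1$, and $1\leq\la_k\lesssim1$ for $k\in\mathcal J$. We must show that
\begin{align}\label{eqn:goal}
\int\rho^{1+3/n}\lesssim J^{1+1/n}\left(|\Omega|r^2\right)^{-1/n}.
\end{align}
This improves on \eqref{eqn:all} by the factor $r^{-2/n}$. We will obtain it from Lemma \ref{lem:freeze}(ii) with $M\sim1/r$, and so we first estimate restrictions to hyperplanes.

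Let $v=\sum_{k\in\mathcal J}c_ku_k$, with $c_k$ real and $\sum c_k^2=1$. In the notation of Lemma \ref{lem:Rellich},
\[
(\Delta+1)v=g:=f-b\ud S\qquad\text{on }\R^n.
\]
The assumption on the eigenvalues gives $\norm f_2\lesssim1/d$. If $x_0$ is the centre of a largest inscribed ball, then $(x-x_0)\cdot\nu\geq r$, and \eqref{eqn:Rellich} gives $\int b^2\ud S\lesssim1/r$.

Put $G=\langle\cdot\rangle^{-n-1}*|g|$, where $\langle x\rangle=(1+|x|^2)^{1/2}$. Since $\Omega$ is convex, the area of $\pa\Omega$ in any ball of radius $R$ is $\lesssim R^{n-1}$. The Cauchy--Schwarz inequality therefore gives $G^2\lesssim\langle\cdot\rangle^{-n-1}*(f^2+b^2\ud S)$, and hence
\begin{align}\label{eqn:G}
\int_\Sigma G^2\ud S\lesssim1/r\qquad\text{if }\Sigma=\pa\Omega\text{ or }\Sigma\text{ is a hyperplane.}
\end{align}
Near the boundary, $G$ also controls averages of $v$.

\begin{lem}\label{lem:boundary}
There is a Schwartz seminorm $\norm\cdot_*$, depending only on $n$, such that for every $x_0\in\pa\Omega$ and every Schwartz function $h$,
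\[
\Big|\int h(x-x_0)v(x)\ud x\Big|\leq\norm h_*G(x_0).
\]
\end{lem}

\begin{proof}{Lemma \ref{lem:boundary}}
Choose coordinates with $x_0=0$ and $\Omega\subset\{x_n>0\}$. We will change $h$ in $\{x_n<0\}$ so that its Fourier transform vanishes on the unit sphere.

Fix $\eta\in C_c^\infty(-\frac12,0)$ with $\eta\geq0$ and $\int\eta=1$. Then $\hat\eta\neq0$ on $[-2,2]$. Let $H$ be the product of $\hat h(\xi)/\hat\eta(\xi_n)$ with a fixed cut-off, supported in $\{|\xi|<2\}$ and equal to $1$ on the unit sphere. Splitting $H$ into its even and odd parts in $\xi_n$, we write
\[
H(\xi)=H_0(\xi',\xi_n^2)+\xi_nH_1(\xi',\xi_n^2).
\]
By Whitney's theorem on even functions \cite{Wh}, $H_0$ and $H_1$ are smooth on the closed half-space, with $C^j$ norms controlled by the $C^{2j+1}$ norm of $H$. We extend them to functions in $C_c^\infty(\R^n)$ by a fixed continuous extension operator, and define
\[
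\hat h_1(\xi)=\hat\eta(\xi_n)\left(H_0(\xi',1-|\xi'|^2)+\xi_nH_1(\xi',1-|\xi'|^2)\right).
\]
Then $h_1$ is a Schwartz function supported in $\{x_n<0\}$, and $\hat h_1=\hat h$ on the unit sphere. Hence
\[
\hat\zeta=(\hat h-\hat h_1)/(1-|\xi|^2)
\]
defines a Schwartz function $\zeta$, which depends linearly and continuously on $h$. In particular $|\zeta(x)|\leq\norm h_*\langle x\rangle^{-n-1}$ for a suitable seminorm, which we may take to be rotation invariant. As $h_1v=0$,
\[
\int hv=\int(h-h_1)v=\int v\,(\Delta+1)\zeta=\int\zeta\ud g,
\]
and the lemma follows.
\end{proof}

Write $D=-i\nabla$. We consider multipliers $m\in C_c^\infty(\R^n)$ of two types, and attach a set $\mathcal E$ of unit vectors to each.
\begin{enumerate}
\item[(I)] $m$ vanishes near the unit sphere. Then $\mathcal E$ consists of all unit vectors.
\item[(II)] $m$ is supported within distance $1/(4n)$ of a unit vector $\omega$. Then $\mathcal E$ consists of the unit vectors $e$ with $|e\cdot\omega|\geq n^{-1/2}$.
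\end{enumerate}
Constants may now depend on $m$. Only finitely many multipliers will be used, and they depend only on $n$.

\begin{lem}\label{lem:flux}
Let $m$ be of type (I) or (II). On every hyperplane with normal in $\mathcal E$, the functions $w_k=m(D)u_k$, $k\in\mathcal J$, satisfy \eqref{eqn:Bessel} with $M\lesssim1/r$.
\end{lem}

\begin{proof}{Lemma \ref{lem:flux}}
By separating real and imaginary parts of the coefficients, it is enough to estimate $w=m(D)v$ with $v$ as above. Note that $w$ is a Schwartz function and that $(1-|\xi|^2)\hat v=\hat g$. For type (I), $w$ is the convolution of $g$ with a fixed Schwartz function. So $|w|\lesssim G$, and \eqref{eqn:G} applies.

For type (II), choose coordinates in which the normal is $e_n$ and $\omega_n\geq n^{-1/2}$. On the support of $m$ we have $\xi_n\gtrsim1$ and $|\xi'|\leq1-1/(4n)$. With $s(\xi')=(1-|\xi'|^2)^{1/2}$, it follows that
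\[
\left(s(D')-D_n\right)w=h*g,\qquad\hat h=\frac m{s+\xi_n},
\]
and the Schwartz seminorms of $h$ are bounded uniformly in the normal. Since $s$ is real, $s(D')$ does not contribute to the derivative of $\int|w(x',x_n)|^2\ud x'$ in $x_n$. Therefore
\[
\sup_{x_n}\int|w(x',x_n)|^2\ud x'\leq2\int|h*g||w|\leq2\int\Big(\int|h(z)||w(x+z)|\ud z\Big)\ud|g|(x).
\]
The contribution of $f$ to the last integral is $\lesssim\norm f_2\norm w_2\lesssim1/d$.

For $x\in\pa\Omega$, apply Lemma \ref{lem:boundary} to translates of the reflected kernel of $m(D)$. This gives $|w(x+z)|\lesssim\langle z\rangle^CG(x)$. So the contribution of $b\ud S$ is $\lesssim\int_{\pa\Omega}|b|G\ud S$, which is $\lesssim1/r$ by \eqref{eqn:G}.
\end{proof}

\begin{proof}{\eqref{eqn:goal}}
Let $q=1+3/n$, and let $\rho$ and $\Theta$ be as in \eqref{eqn:T} for the family $U=(u_k)_{k\in\mathcal J}$. Fix $L$, depending only on $n$, so large that $|\Delta K|\leq K$. By \eqref{eqn:trace}, and by \eqref{eqn:heat} with $t=1$,
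\begin{align}\label{eqn:compare}
\tr\Theta_K\sim\rho_K,\qquad\rho\lesssim\rho_K.
\end{align}

We first reduce to bounded frequencies. The expression $\mathcal N(W)=\norm{K*|W|^2}_q^{1/2}$ is a translation invariant norm on vector-valued functions. Fix a Schwartz function $\varphi$ with $\int\varphi=1$ and $\hat\varphi$ compactly supported, and let $\varphi_R=R^n\varphi(R\,\cdot)$. The fundamental theorem of calculus, Minkowski's inequality and \eqref{eqn:compare} give
\[
\mathcal N(U-\varphi_R*U)\lesssim R^{-1}\mathcal N(\nabla U)\lesssim R^{-1}\mathcal N(U)<\infty.
\]
So $\mathcal N(U)\leq2\mathcal N(\varphi_R*U)$ for some $R$ depending only on $n$. A partition of unity splits $\hat\varphi_R$ into finitely many multipliers $m$ of types (I) and (II). By \eqref{eqn:compare} and Young's inequality, it is now enough to prove \eqref{eqn:goal} with $\rho$ replaced by
\[
\rho_w=\sum_{k\in\mathcal J}|w_k|^2,\qquad w_k=m(D)u_k,
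\]
for each of these multipliers.

Every Schwartz function is bounded by a multiple of $K$. Hence
\begin{align}\label{eqn:dominate}
\rho_w\lesssim\rho_K,\qquad\sum_k|\pa_ew_k|^2\lesssim\Theta_K[e]\quad\text{for all }e.
\end{align}
Let $A$ be given by Proposition \ref{prop:A} with $\ell_j=N_j$. By \eqref{eqn:Fj} we have $B\lesssim J$. Using \eqref{eqn:A2}, \eqref{eqn:dominate} and Lemmas \ref{lem:freeze}(ii) and \ref{lem:flux}, we obtain
\begin{align}\label{eqn:two}
\int\Theta_K:A\lesssim J,\qquad\int\left(r^2S(A)\right)^{1/(n-1)}\rho_w^{1+2/(n-1)}\lesssim J.
\end{align}

We claim that at each point, $A$ has a unit eigenvector $e\in\mathcal E$ with $\rho_w\lesssim\Theta_K[e]$. For type (I), choose from an orthonormal eigenbasis a vector with $\Theta_K[e]\geq\frac1n\tr\Theta_K$, and use \eqref{eqn:compare} and \eqref{eqn:dominate}. For type (II), every orthonormal basis contains some $e\in\mathcal E$. Since $|e\cdot\xi|\gtrsim1$ on the support of $m$, $w_k$ is the convolution of $\pa_eu_k$ with a Schwartz function whose seminorms are bounded uniformly in $e$. This proves the claim.

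For this eigenvector we have $A[e]\rho_w\lesssim\Theta_K:A$ and $\det A\leq A[e]\,S(A)$. Therefore
\[
(r^2\det A)^{1/n}\rho_w^{1+2/n}\lesssim(\Theta_K:A)^{1/n}\left(\left(r^2S(A)\right)^{1/(n-1)}\rho_w^{1+2/(n-1)}\right)^{(n-1)/n}.
\]
By H\"older's inequality and \eqref{eqn:two}, the left hand side has integral $\lesssim J$. Finally, \eqref{eqn:A1} gives $\det A\gtrsim|\Omega|\rho_w/J$, and \eqref{eqn:goal} follows.
\end{proof}

\section{The case of iterated sectors}\label{sec:sharp}

We now show that Theorem \ref{thm:Main} is sharp. The examples are an iterated version of the thin sectors in \cite{vdB}, and the eigenfunctions are whispering gallery modes in $n-1$ variables at once.

\begin{prop}\label{prop:sharp}
Given $N_1\geq\cdots\geq N_n>0$, there is a convex domain $\Omega$, whose John ellipsoid has semi-axes comparable to the $N_j$, with the following property. Let $\la\geq N_n^{-2}$ and $\varepsilon_0\leq\varepsilon\leq1$, where
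\[
\varepsilon_0=\prod_{j=1}^{n-1}(\la N_j^2)^{-1/3}\sim V(\la)/|\Omega|.
\]
Then there is a set $E$ with $|E|\lesssim\varepsilon|\Omega|$, and there are at least $c_n\varepsilon^{3/2}\la^{n/2}|\Omega|$ orthonormal eigenfunctions with eigenvalues comparable to $\la$, each having at least half of its mass in $E$.
\end{prop}

\begin{proof}{Proposition \ref{prop:sharp}}
Define $\alpha_j\in(0,\pi/6]$ by $\sin\alpha_j=N_{j+1}/(2N_j)$, and set
\[
\Omega=\left\{x:\ |x|<N_1,\quad|(x_{j+1},\ldots,x_n)|<x_j\tan\alpha_j\ \text{ for }1\leq j\leq n-1\right\}.
\]
This is an intersection of convex sets. In spherical coordinates it is the product domain
\[
0<|x|<N_1,\qquad0<\theta_j<\alpha_j\quad(j\leq n-2),\qquad|\theta_{n-1}|<\alpha_{n-1}.
\]
It lies in the box $\prod[-N_j,N_j]$, and its volume is $\sim N_1^n\prod\alpha_j^{n-j}\sim\prod N_j$. So its John ellipsoid has the required semi-axes.

We separate variables, absorbing the square root of the volume density into each factor. The factor in $\theta_{n-1}$ is a Dirichlet sine function of frequency $\kappa_{n-1}=\pi l/(2\alpha_{n-1})$, with $l$ a positive integer. For $j=n-1,\ldots,1$ in turn, the remaining factors solve the Dirichlet problems
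\begin{align}\label{eqn:ode}
-f_j''+\left(\kappa_j^2-\tfrac14\right)W_jf_j=\kappa_{j-1}^2f_j,\qquad0<t_j<a_j.
\end{align}
Here $t_1=|x|$, $a_1=N_1$ and $W_1=t^{-2}$. For $j\geq2$, $t_j=\theta_{j-1}$, $a_j=\alpha_{j-1}$ and $W_j=\sin^{-2}t$. The resulting eigenfunction $u$ has eigenvalue $\kappa_0^2$. When the factors are normalized, $u^2\ud x$ is a product measure with marginal $f_j^2\ud t_j$ in the variable $t_j$. Note that $\kappa_j\geq3$ for $j\geq1$, and that $W_j\sim t^{-2}$ and $-W_j'\sim t^{-3}$ on $(0,a_j]$.

Choose $\delta_j\in[(\la N_j^2)^{-1/3},1]$, for $1\leq j\leq n-1$, with product $\varepsilon$. We take $f_j$ to be the $i_j$-th eigenfunction of \eqref{eqn:ode}, where
\[
\sqrt\la N_n\leq l\leq2\sqrt\la N_n,\qquad1\leq i_j\leq\sqrt\la N_j\delta_j^{3/2}.
\]
This gives $\gtrsim\varepsilon^{3/2}\la^{n/2}|\Omega|$ orthonormal eigenfunctions.

Suppose that $\kappa_j\sim\sqrt\la N_j$, as is the case for $j=n-1$. The min-max principle, with test functions supported in $((1-\delta_j/2)a_j,a_j)$, gives
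\[
0\leq\kappa_{j-1}^2-\left(\kappa_j^2-\tfrac14\right)W_j(a_j)\lesssim a_j^{-2}\left(\kappa_j^2\delta_j+i_j^2\delta_j^{-2}\right)\lesssim a_j^{-2}\kappa_j^2\delta_j.
\]
In particular $\kappa_{j-1}\sim\kappa_j/a_j$. By induction, $\kappa_j\sim\sqrt\la N_j$ for all $j\geq1$, and $\kappa_0^2\sim\la$.

Since $W_j(t)-W_j(a_j)\gtrsim(a_j-t)/a_j^3$, the same estimate and the energy identity for \eqref{eqn:ode} show that
\[
\int_0^{a_j}(a_j-t)f_j(t)^2\ud t\lesssim a_j\delta_j.
\]
For a large constant $C$, Markov's inequality now shows that the set
\[
E=\left\{x\in\Omega:\ a_j-t_j\leq Ca_j\delta_j\text{ for }1\leq j\leq n-1\right\}
\]
carries at least half of the mass of each of these eigenfunctions. Its volume is $\lesssim\delta_1\cdots\delta_{n-1}|\Omega|=\varepsilon|\Omega|$.
\end{proof}

Taking $\varepsilon=\varepsilon_0$ and using H\"older's inequality, we see that the bound $\norm{u_k}_p\lesssim V(\la_k)^{1/p-1/2}$ is also sharp for $2\leq p\leq2+6/n$.

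We have not found the sharp uniform bounds for larger $p$. The radial eigenfunctions of a ball show that the same estimate fails for $p>2+6/(n-1)$. For $p=\infty$, Proposition \ref{prop:sup} has the best power of the diameter, by \cite{vdB}. On a fixed smooth domain, however, it is weaker than the bound $O(\la_k^{(n-1)/4})$; see \cite{SS}.

\begin{ques}
Does the estimate $\norm{u_k}_p\leq C_nV(\la_k)^{1/p-1/2}$ hold on all convex domains up to $p=2+6/(n-1)$? For larger $p$, what is the sharp joint dependence on $\la_k$ and $N_1,\ldots,N_n$?
\end{ques}

\end{document}
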